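\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{setup}[theo]{Setting}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[K\"ahler fibrations with nef relative anti-canonical bundle]
{Fibrations of compact K\"ahler manifolds\\ with nef relative anti-canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
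We prove that every fibration between compact K\"ahler manifolds with nef
relative anti-canonical bundle is locally constant. Neither the morphism nor
its fibers are assumed to be projective, and a klt boundary is allowed.
We also treat almost holomorphic fibrations, which become locally constant
on a finite \'etale cover. The proof uses direct image sheaves defined on the
total space by jets along the leaves, the relative MRC fibration, and Hodge theory.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and the main results}

This paper concerns the rigidity of fibrations whose relative anti-canonical
bundle is nef. The guiding problem is the following relative form of the
conjecture of Demailly--Peternell--Schneider on the Albanese map \cite{DPS96}.

\begin{conj}\label{conj}
Let $f\colon X\to Y$ be a fibration between compact K\"ahler manifolds, and let
$\Delta$ be an effective $\QQ$-divisor such that $(X,\Delta)$ is klt.
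If $-(K_{X/Y}+\Delta)$ is nef, then $f$ is a locally constant fibration of $(X,\Delta)$.
\end{conj}

Here \emph{locally constant} means that $(X,\Delta)$ is isomorphic over $Y$ to
$(\widetilde Y\times(F,\Delta_F))/\pi_1(Y)$ for some representation
$\pi_1(Y)\to\Aut(F,\Delta_F)$, where $\widetilde Y$ is the universal cover.
In particular, $f$ is a holomorphic fiber bundle, and it is a product if $Y$
is simply connected.

For projective manifolds, the relative problem was taken up by
Peternell--Serrano \cite{PS98} and solved through the works
\cite{Cao19,CH19,CCM21}. Further results in the projective case concern
non-nef loci \cite{EIM23} and foliations \cite{Dru17,Ou21}.
In the K\"ahler case, local triviality is known when $K_{X/Y}+\Delta$ is
numerically trivial \cite{CGP23}. After partial results in \cite{MW23,NW23},
Matsumura--Wang--Wu--Zhang \cite{MWWZ} established the absolute structure
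theorem, in which $-(K_X+\Delta)$ is nef, even for singular spaces and
generalized pairs. Their theorem concerns the MRC (maximally rationally
connected) fibration, whose fibers are projective and whose base has vanishing
first Chern class. In Conjecture \ref{conj} the base is arbitrary, and the
fibers need not carry any ample line bundle. To our knowledge, the conjecture
has remained open in this generality.

We prove the conjecture under a weaker hypothesis.

\begin{theo}\label{main1}
Conjecture \ref{conj} is true. It suffices to assume that $(F,\Delta|_F)$ is
klt for a general fiber $F$, and that $-(K_{X/Y}+\Delta)$ is pseudo-effective
with non-nef locus not dominating $Y$. In this case $-(K_{X/Y}+\Delta)$ is
automatically nef.
\end{theo}

Theorem \ref{main1} is deduced from the next result. It gives, for all compact
K\"ahler manifolds, a structure theorem for almost holomorphic maps of the kind
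anticipated in \cite[Section 5]{Mat22}.

\begin{theo}\label{main2}
Let $\varphi\colon X\dashrightarrow Y$ be an almost holomorphic fibration of a
compact K\"ahler manifold, and let $\cF\subset T_X$ be the induced foliation.
Let $\Delta$ be an effective $\QQ$-divisor such that $(F,\Delta|_F)$ is klt for
a general fiber $F$. Assume that $L:=-(K_{\cF}+\Delta)$ is pseudo-effective
and that its non-nef locus does not dominate $Y$. Then:
\begin{enumerate}
\item $T_X=\cF\oplus\cH$ for a foliation $\cH$, and every component of $\Delta$
is $\cH$-invariant and dominates $Y$;
\item $L$ is nef;
\item on a finite \'etale cover $X'\to X$, the pull-back of $\cF$ is the relative
tangent bundle of a locally constant fibration $(X',\Delta')\to Y'$, where
$\Delta'$ is the pull-back of $\Delta$.
\end{enumerate}
\end{theo}

\begin{rem}
The K\"ahler assumption cannot be dropped: the twistor family
$X\to\mathbb P^1$ of a K3 surface is not locally trivial, although
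$-K_{X/\mathbb P^1}$ is the pull-back of $\cO(2)$. The klt assumption cannot be
weakened to lc by \cite{BFPT}. The cover in (3) is needed, as is shown by
$(E\times\mathbb P^1)/\mu_2\to\mathbb P^1/\mu_2$, where $\mu_2$ acts on the
elliptic curve $E$ by a translation and non-trivially on $\mathbb P^1$.
\end{rem}

\subsection{Strategy of the proof of Theorem \ref{main2}}

We factor $\varphi$ through its relative MRC fibration
$g\colon X\dashrightarrow W$. The fibers of $g$ are projective, so that direct
image sheaves are available. The fibers of $W\dashrightarrow Y$ turn out to be
Calabi--Yau manifolds, so that Hodge theory is available.

Section \ref{sec3} treats $g$. We show that suitably normalized direct images
are numerically flat by the fiber product argument of \cite{Cao19,CH19}.
As in \cite[Section 2.3]{MW23}, this argument is run with a line bundle that is
only relatively ample. The difficulty is that $g$ may have points of
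indeterminacy, multiple fibers and reducible fibers, and that nothing is known
about $K_W$. We therefore define the direct images on $X$ instead of $W$,
extending them across the bad divisors by means of jets along the leaves.
Every estimate at the boundary then reduces to the mean value inequality on a
plaque, and no exceptional divisors have to be tracked. A bound on vanishing
orders shows that the resulting flat connection is transverse to the leaves.

Section \ref{sec4} shows that the foliation induced on $W$ has numerically
trivial canonical bundle, and constructs its complement from a holomorphic
form. The relative MRC fibration and Bergman kernels are also used by Fu--Wang
\cite{FW26}, to prove pseudo-effectivity of the anti-canonical class of the base.
Besides standard results, the proof relies on Ou's uniruledness criterion
\cite{Ou25}. It does not use \cite{MWWZ}.

\subsection*{Notation and Conventions}

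Line bundles are written additively. A singular metric is written $e^{-\psi}$,
and $\psi$ is called a \emph{weight}. Its curvature is $dd^c\psi$.
An effective $\QQ$-divisor $\Delta$ has a canonical weight $\psi_\Delta$ with
$dd^c\psi_\Delta=[\Delta]$. A \emph{fibration} is a proper surjective morphism
with connected fibers. An \emph{almost holomorphic fibration} is a meromorphic
map that restricts to a fibration between dense Zariski open sets. Its fibers
define a saturated integrable subsheaf $\cF\subset T_X$, and
$K_{\cF}:=\det\cF^*$. A set \emph{does not dominate} the base if it is disjoint
from almost every fiber.

We freely use Ehresmann's theorem: a smooth fibration is locally constant if its
relative tangent bundle has an integrable holomorphic complement that is tangent
to the boundary divisor. Its base is K\"ahler if its total space is, by fiber
integration.

\section{Preliminary Results}

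\subsection{Non-nef loci and relative Bergman kernels}

Let $\alpha$ be a pseudo-effective class on a compact K\"ahler manifold
$(X,\omega)$. A point $x$ lies outside the \emph{non-nef locus} of $\alpha$ if
$\alpha$ contains currents $T_\e\geq-\e\omega$ whose Lelong numbers at $x$ tend
to $0$ as $\e\to0$. We use the following consequence of
\cite[Section 3, Theorem 3.17]{Bou04}.

\begin{lemm}\label{nonnef}
For every $\e>0$, the class $\alpha$ contains a current $T\geq-\e\omega$ with
analytic singularities that is smooth outside the non-nef locus of $\alpha$.
\end{lemm}

The next theorem is due to \cite{BP08,PT18,HPS18} for projective morphisms,
and to \cite{Cao17,Wan21} for K\"ahler morphisms.

\begin{theo}\label{bergman}
Let $g\colon U\to S$ be a smooth fibration from a K\"ahler manifold. Let $G$ be a
line bundle with a weight $\psi$ such that $dd^c\psi\geq-g^*\gamma$, where
$\gamma$ is a smooth closed $(1,1)$-form. Assume that $g_*(kK_{U/S}+G)\neq0$ and
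that $e^{-\psi/k}$ is locally integrable on almost every fiber. For
$u\in H^0(U_s,kK_{U_s}+G)$, put $\|u\|^{2/k}:=\int_{U_s}|u|^{2/k}e^{-\psi/k}$.
\begin{enumerate}
\item The function $x\mapsto\sup_{\|u\|\leq1}\log|u(x)|^2$ agrees almost
everywhere with a weight $\beta$ on $kK_{U/S}+G$ such that
$dd^c\beta\geq-g^*\gamma$.
\item If $k=1$, the dual norm satisfies $dd^c\log\|\xi\|^2\geq-\gamma$ for every
non-zero local section $\xi$ of $(g_*(K_{U/S}+G))^*$.
\end{enumerate}
\end{theo}

The references state the case $\gamma=0$. The general case follows by adding
a local potential of $\gamma$ to $\psi$.

\subsection{A flatness criterion}

Following \cite{MW23}, we call a reflexive sheaf $\cV$ on $(X,\omega)$
\emph{weakly positively curved} if, for every $\e>0$, there is a measurable
Hermitian metric $H_\e$ on $\cV^*$, finite and non-degenerate almost everywhere,
such that $\log H_\e(\xi)$ agrees almost everywhere with an $\e\omega$-psh
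function for every non-zero local section $\xi$ of $\cV^*$.
A vector bundle is \emph{numerically flat} if it is an iterated extension of
Hermitian flat bundles. Such a bundle is nef and semistable \cite{DPS94}.

The following is a variant of the main theorem of \cite{Wu22}. We give a proof
because the notion of positivity used there is different.

\begin{prop}\label{flat}
Let $\cV$ be a weakly positively curved reflexive sheaf on a compact K\"ahler
$n$-fold with $c_1(\cV)\cdot\omega^{n-1}\leq0$. Then $\cV$ is a numerically flat
vector bundle.
\end{prop}

\begin{proof}
Let $r$ be the rank of $\cV$. The set $Z$ where $\cV$ is not locally free has
codimension at least $3$. Locally on $X\setminus Z$, and up to a potential of
$\e\omega$, the metric $H_\e$ is a decreasing limit of smooth Griffiths
semi-negative metrics, obtained by convolution. Taking exterior powers, we see
that $\det\mathcal S^*$ is pseudo-effective for every subsheaf
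$\mathcal S\subset\cV^*$. Hence $\cV$ is semistable and $c_1(\cV)=0$.

The weight $\log\det H_\e$ on $\det\cV$ has curvature at least $-r\e\omega$,
so its Lelong numbers are $O(\e)$. As $H_\e$ is locally bounded above, we have
$H_\e(\xi)\geq c_\e(\det H_\e)|\xi|^2$ locally on $X\setminus Z$.

Take a K\"ahler modification $\mu\colon X'\to X$, isomorphic over $X\setminus Z$,
such that $E:=\mu^*\cV^*/\mathrm{torsion}$ is locally free. Let $P$ be the bundle
of lines in $E$, and put $\zeta:=c_1(\cO_P(1))$. Since $E$ is generated by local
sections of $\cV^*$, the weight defined by $H_\e$ on $\cO_P(1)$ is locally
bounded above, and so it extends to $P$. Its Lelong numbers over $X\setminus Z$
are $O(\e)$. Thus $\zeta$ is pseudo-effective, and its non-nef locus lies over $Z$.

Let $\kappa$ be a K\"ahler class on $P$. By Lemma \ref{nonnef}, on a
modification of $P$ we have $\zeta+\e\kappa=\alpha+D$, where $\alpha$ is nef and
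the divisor $D$ lies over $Z$. The class $\omega^{n-2}$ vanishes on $D$, whence
\[
(\zeta+\e\kappa)^{r+1}\cdot\omega^{n-2}=\alpha^{r+1}\cdot\omega^{n-2}\geq0 .
\]
Letting $\e\to0$, we get $(c_1(E)^2-c_2(E))\cdot\omega^{n-2}\geq0$. As $Z$ has
codimension at least $3$, this says that
$\mathrm{ch}_2(\cV)\cdot\omega^{n-2}\geq0$.

Let $\mathcal Q_i$ be the torsion-free Jordan--H\"older factors of $\cV$.
By \cite{BS94} and the Hodge index theorem,
$\mathrm{ch}_2(\mathcal Q_i)\cdot\omega^{n-2}\leq0$, and equality forces
$\mathcal Q_i^{**}$ to be Hermitian flat and equal to $\mathcal Q_i$ in
codimension $2$. By additivity, equality holds for all $i$. So $\cV$ is an
iterated extension of Hermitian flat bundles outside a set of codimension at
least $3$. Removing such a set does not change $H^1$ of a vector bundle
\cite{Sch61}, and hence the extensions extend to $X$. We conclude by reflexivity.
(For $n=1$, use the Narasimhan--Seshadri theorem.)
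\end{proof}

\begin{theo}[{\cite[Section 3]{Sim92}, see also \cite{Den21}}]\label{simpson}
Numerically flat bundles on a compact K\"ahler manifold carry canonical flat
holomorphic connections. These are compatible with tensor products, and every
holomorphic map between two such bundles is horizontal.
\end{theo}

\subsection{Relative polarizations}

\begin{lemm}[{cf.\ \cite{CH24}}]\label{proj}
Let $g\colon M\to W$ be a fibration between compact K\"ahler manifolds whose
general fiber $R$ is rationally connected. Then there are a line bundle $A_M$
and a real $(1,1)$-class $\beta$ on $W$ such that $c_1(A_M)+g^*\beta$ is K\"ahler.
\end{lemm}

\begin{proof}
Put $d:=\dim R$. As $R$ has no holomorphic $1$-forms or $2$-forms, a holomorphic
$2$-form $\tau$ on $M$ is a pull-back over the smooth locus of $g$. It is then
a multiple of the pull-back of the holomorphic form $g_*(\tau\wedge\omega_M^d)$.
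Hence a rational class $a$ close to $[\omega_M]$ can be written as
$a=a_1+g^*\gamma$, with $a_1$ K\"ahler and $\gamma$ of type $(2,0)+(0,2)$.
Put $v:=(d+1)\,a^d\cdot R\in\QQ_{>0}$. Then
$g_*(a^{d+1})=g_*(a_1^{d+1})+v\gamma$, so that
\[
a-v^{-1}g^*g_*(a^{d+1})=a_1-v^{-1}g^*g_*(a_1^{d+1})
\]
is both rational and of type $(1,1)$. A multiple of this class is the required
$c_1(A_M)$.
\end{proof}

\section{Rationally Connected Fibrations and Direct Image Sheaves}\label{sec3}

\begin{setup}\label{setup}
Let $g\colon(X,\omega)\dashrightarrow(W,\omega_W)$ be an almost holomorphic
fibration between compact K\"ahler manifolds. Assume that its general fiber $R$
is rationally connected, and put $d:=\dim R$. Let $\cR$ be the induced foliation,
and let $\Delta$ be an effective $\QQ$-divisor with $(R,\Delta|_R)$ klt.

We call a weight \emph{tame} if it is bounded on almost every fiber. We call a
$\QQ$-line bundle on $X$ \emph{weakly nef} if, for every $\e>0$, it has a tame
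weight with curvature at least $-\e\omega$. Assume that there is a weakly nef
$\QQ$-line bundle $L$ such that
\[
Q:=-(K_{\cR}+\Delta+L)
\]
is pseudo-effective and numerically trivial on $R$.
\end{setup}

The goal of this section is the following theorem.

\begin{theo}\label{rc}
In Setting \ref{setup}, we have $c_1(Q)=0$, and $L$ is nef. Moreover, $\cR$ is
the relative tangent bundle of a locally constant fibration $(X,\Delta)\to W_0$,
and every component of $\Delta$ dominates $W_0$.
\end{theo}

If $d=0$, then the pseudo-effective classes $\Delta$, $L$, $Q$ have sum zero,
and the theorem is clear. We assume $d\geq1$ from now on.

\subsection{Flow boxes and auxiliary weights}

Fix a K\"ahler modification $\pi\colon M\to X$ such that $g_M:=g\circ\pi$ is
holomorphic. Let $U\subset X$ and $W^\circ\subset W$ be Zariski open sets such
that $g\colon U\to W^\circ$ is a smooth fibration and $\pi$ is an isomorphism
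over $U$. We shrink them whenever a new line bundle is considered, so that its
direct image is locally free and commutes with base change.

A \emph{boundary divisor} is a prime divisor $P\subset X\setminus U$. The set $U$
is a union of leaves of $\cR$. So a general point of $P$ has a coordinate
neighborhood $\mathbb D^d\times\mathbb D^{n-d}\ni(z,t)$ in which $\cR$ is spanned
by the $\partial/\partial z_i$ and $X\setminus U=P=\{t_1=0\}$. We call it a
\emph{flow box}, and take it relatively compact in a larger one. For $t_1\neq0$,
the \emph{plaque} $\mathbb D^d\times\{t\}$ is an open subset of a fiber $R_t$.

\begin{lemm}\label{weights}
\begin{enumerate}
\item There are a quasi-psh function $\rho$ on $X$, smooth on $U$, and a constant
$C_0$ with the following property. Let $\phi$ be a weight over $U$ on a
$\QQ$-line bundle of $X$, with $dd^c\phi\geq-\eta\,g^*\omega_W$ for some $\eta>0$.
If $\phi$ is bounded above near the general points of each boundary divisor,
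then $\phi+\eta\rho$ extends to a weight on $X$ with curvature at least
$-C_0\eta\,\omega$.
\item There is a line bundle on $X$ that is ample on the general fiber. Every
$\QQ$-line bundle $B$ with this property has a tame weight $b$, locally bounded
above on $X$, such that $dd^cb\geq c\,\omega-Cg^*\omega_W$ on $U$ for some $c,C>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Write $\pi_*g_M^*\omega_W=\theta+dd^c\rho$ with $\theta$ smooth and
$\theta\leq C_0\omega$. Then apply the extension theorems for psh functions.

(2) Take $A_M$ as in Lemma \ref{proj}. Then $(\pi_*A_M)^{**}$ is ample on the
general fiber. Given $B$, choose $m$ such that $G:=m\pi^*B-A_M$ is a line bundle
that is globally generated on the general fiber. Cover $W$ by finitely many open
sets $W_\alpha$ such that $g_{M*}G$ has generators $s_{\alpha j}$ near
$\overline W_\alpha$. Choose smooth functions $\chi_\alpha$ supported in
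$W_\alpha$ with $\sum\chi_\alpha^2=1$, and put
\[
\phi_\alpha:=\log\sum_j|s_{\alpha j}|^2,\qquad
\phi:=\log\sum_\alpha\chi_\alpha^2e^{\phi_\alpha}.
\]
The differences $\phi_\alpha-\phi$ are bounded over $W_\alpha$, and the forms
$\chi_\alpha^2\,dd^c\log\chi_\alpha^2$ are bounded. By convexity,
\[
dd^c\phi\geq\sum_\alpha e^{\phi_\alpha-\phi}\chi_\alpha^2\,dd^c\log\chi_\alpha^2
\geq-Cg_M^*\omega_W .
\]
Add to $\phi$ a smooth weight on $A_M$ with curvature at least
$c\,\pi^*\omega-Cg_M^*\omega_W$, and divide by $m$.
\end{proof}

\subsection{Direct image sheaves along the leaves}

Let $B$ be a line bundle on $X$, and put $r:=h^0(R,B)\geq1$. Fix a flow box,
a trivialization of $B$ on it, and a point $(0,t_0)\in P$. An \emph{adapted frame}
at $(0,t_0)$ consists of holomorphic functions $e_1,\dots,e_r$, defined for
$z\in\mathbb D^d$ and $t$ near $t_0$, with the following two properties:
\begin{itemize}
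\item for $t_1\neq0$, the $e_a(\cdot,t)$ are the restrictions of a basis of
$H^0(R_t,B)$;
\item $\partial_z^{I_a}e_b(0,t)=\delta_{ab}$ for some multi-indices $I_1,\dots,I_r$.
\end{itemize}

\begin{lemm}\label{sheaf}
In a flow box, adapted frames exist at $(0,t_0)\in P$ for $t_0$ outside a proper
analytic subset. There is a reflexive sheaf $\cV(B)$ on $X$ that extends
$g^*g_*B$ from $U$ and has every adapted frame as a local frame. Furthermore:
\begin{enumerate}
\item evaluation $\cV(B)\to B$, multiplication
$\cV(B)\otimes\cV(B')\to\cV(B+B')$, and the inclusion $\cV(B-D)\to\cV(B)$ for an
effective divisor $D$ are morphisms on $X$;
\item if a line bundle $N$ is trivial on the general fiber, then its adapted
frames vanish nowhere, and $\cV(B+N)=\cV(B)\otimes N$.
\end{enumerate}
\end{lemm}

\begin{proof}
Take local sections $s_1,\dots,s_r$ of $g_{M*}\pi^*B$ that are generically
independent, and regard them as functions on the flow box. Choose
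$I=(I_1,\dots,I_r)$ so that the Wronskian
$w_I(t):=\det(\partial_z^{I_a}s_b(0,t))$ has the smallest possible vanishing
order along $\{t_1=0\}$. Put $e:=s\cdot(\partial_z^{I_a}s_b(0,t))^{-1}$.
By Cramer's rule, the Taylor coefficients of the $e_a$ in $z$ are multiples of
ratios $w_{I'}/w_I$. They are holomorphic near a point $t_0$ at which $w_I$ is a
unit times a power of $t_1$. Hence the meromorphic functions $e_a$ have no poles
there, and they form an adapted frame.

Put $\mathcal G:=(\pi_*g_M^*g_{M*}\pi^*B)^{**}$. Let $J^k$ be the reflexive sheaf
of $k$-jets of $B$ along $\cR$, that is, the reflexive hull of the natural
quotient of the bundle of $k$-jets. Taking jets defines a morphism
$\mathcal G\to J^k$. Let $\Sigma$ be the sum of the boundary divisors. For
$k\gg0$ and then $m\gg0$, let $\cV(B)$ be the reflexive hull of the kernel of
\[
\mathcal G(m\Sigma)\longrightarrow J^k(m\Sigma)/J^k .
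\]
For an adapted frame and $k\geq\max|I_a|$, a combination $\sum c_ae_a$ with
meromorphic coefficients has holomorphic $k$-jet near $(0,t_0)$ exactly when all
the $c_a$ are holomorphic. Applying this at one point of each boundary divisor,
we see that $\cV(B)$ does not depend on $k$ and $m$. It follows that every
adapted frame is a frame of $\cV(B)$.

In particular, a family of sections on the fibers $R_t$ defines a local section
of $\cV(B)$ as soon as it is holomorphic on the flow box. This gives (1) in
codimension $1$, and hence on $X$. In (2), an adapted frame $e$ of $N$ has no
zeros for $t_1\neq0$, and $e(\cdot,t_0)\not\equiv0$. So it has no zeros, by
Hurwitz's theorem. The last assertion follows.
\end{proof}

\subsection{Positivity of the direct image sheaves}

Let $U_r$ be the $r$-fold fiber product of $U$ over $W^\circ$, and write $g$ also
for its projection to $W^\circ$. For a line bundle, divisor or weight on $X$,
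the subscript $r$ denotes the sum of its $r$ pull-backs to $U_r$. A line bundle
$N$ that is trivial on the general fiber comes from $W^\circ$, and we regard it
as a line bundle on $U_r$ too. Over a flow box we trivialize $N$ by an adapted
frame.

\begin{lemm}\label{key}
Let $B$ be globally generated and $N$ trivial on the general fiber. Let $\psi$ be
a weight on $B_r-N-kK_{U_r/W^\circ}$ such that:
\begin{enumerate}
\item[(a)] $dd^c\psi\geq-\eta\,g^*\omega_W$;
\item[(b)] $e^{-\psi/k}$ is locally integrable on almost every fiber;
\item[(c)] $\psi(z_1,\dots,z_r,t)$ is bounded above over flow boxes at the general
points of each boundary divisor, with respect to frames of $B$, $N$ and $K_{\cR}$.
\end{enumerate}
Then $rB-N$ has a tame weight on $X$ with curvature at least $-C_0\eta\,\omega$.
\end{lemm}

\begin{proof}
Let $\beta$ be the weight on $B_r-N$ given by Theorem \ref{bergman}\,(1).
On almost every fiber, the supremum defining $\beta$ is a continuous psh weight,
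by (b) and global generation. It therefore equals $\beta$ at every point of such
a fiber. So the restriction of $\beta$ to the diagonal $U\subset U_r$ is a tame
weight on $rB-N$, with curvature at least $-\eta\,g^*\omega_W$.

Let $u$ be a section on $R_t^r$ with $\|u\|\leq1$. For $z\in\frac12\mathbb D^d$,
the mean value inequality and (c) give
\[
|u(z,\dots,z)|^{2/k}\leq C\int_{(\mathbb D^d)^r}|u|^{2/k}\,d\lambda
\leq C'\int_{R_t^r}|u|^{2/k}e^{-\psi/k}\leq C',
\]
with $C'$ independent of $t$. Now apply Lemma \ref{weights}\,(1).
\end{proof}

\begin{prop}\label{pos}
We have $c_1(Q)=0$. Moreover, let $B$ be a line bundle that is very ample on the
general fiber, and put $r:=h^0(R,B)$. Then:
\begin{enumerate}
\item $rB-\det\cV(B)$ is weakly nef.
\item Let $N$ be a $\QQ$-line bundle, trivial on the general fiber, such that
$B-N$ is weakly nef. Then $\det\cV(B)-rN$ is pseudo-effective. If $N=0$, then
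$\cV(B)$ is weakly positively curved.
\item If $B$ is weakly nef and $D$ is a component of $\Delta$, then $pB-D$ is
weakly nef for $p\gg0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\lambda_\delta$ be a tame weight on $L$ with curvature at least
$-\delta\omega$. Below, $k$ is a sufficiently divisible integer, and the
constants $c$, $C$ come from Lemma \ref{weights}\,(2).

Let $b$ be the weight on $B$ given by that lemma. The bundle $kQ$ is trivial on
$R$, because $R$ is rationally connected. On
$(B-kQ)-kK_{\cR}=B+k\Delta+kL$, consider the weight
$b+k\psi_\Delta+k\lambda_\delta$ with $k\delta\leq c$. By Lemma \ref{key} with one
factor, $B-kQ$ has a weight with curvature at least $-C_0C\omega$. Letting
$k\to\infty$, we find that $-Q$ is pseudo-effective. Hence $c_1(Q)=0$.
Replacing $L$ by the numerically equivalent $L+Q$, we assume from now on that
\[
K_{\cR}+\Delta+L=0 .
\]

(1) Put $N:=\det\cV(B)$. The determinant of the evaluation map is a section $s$
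of $B_r-N$ that is non-zero on every fiber of $U_r$. In an adapted frame it is
$\det(e_a(z_j,t))$, which is holomorphic over the flow box. Choose $k$ so large
that $(R^r,\Delta_r+\frac1k\operatorname{div}s)$ is klt for general $R$.
Let $b$ be the weight on $rB-N$ given by Lemma \ref{weights}\,(2). Then
\[
\psi:=k(\psi_\Delta)_r+k(\lambda_\delta)_r+(1-\e)\log|s|^2+\frac{\e}{r}\,b_r
\]
is a weight on $B_r-N-kK_{U_r/W^\circ}$. For $k\delta\leq\e c/r$, it satisfies the
hypotheses of Lemma \ref{key} with $\eta=\e C$. As $\e$ is arbitrary, this
proves (1).

(2) Let $\chi_\delta$ be a tame weight on $B-N$ with curvature at least
$-\delta\omega$, and let $b$ be the weight on $B-N$ given by Lemma
\ref{weights}\,(2). For $2\delta\leq\e c$, the weight
\[
\psi:=\psi_\Delta+\lambda_\delta+(1-\e)\chi_\delta+\e b
\]
on $B-N-K_{\cR}$ has curvature at least $-\e Cg^*\omega_W$, and $e^{-\psi}$ is
locally integrable on almost every fiber.

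Suppose first that $N=0$. Let $H$ be the pull-back to $\cV(B)^*|_U$ of the dual
norm in Theorem \ref{bergman}\,(2). The dual of an adapted frame is given by the
functionals $u\mapsto\partial_z^{I_a}u(0,t)$. Since $\psi$ is bounded above,
Cauchy's inequality on the plaque gives
$|\partial_z^{I_a}u(0,t)|^2\leq C'\|u\|^2$ uniformly in $t$. So $H$ is bounded
above near the general points of each boundary divisor. By Lemma
\ref{weights}\,(1), the metrics $He^{\e C\rho}$ show that $\cV(B)$ is weakly
positively curved.

In general, we make the same construction after trivializing a multiple of $N$,
locally over $W^\circ$ and on flow boxes, by frames that are constant along the
fibers. A change of frame multiplies $H$ by the appropriate power of the
transition function. Thus $\log\det H+r\e C\rho$ is a global weight on
$\det\cV(B)-rN$, with curvature at least $-rC_0C\e\,\omega$.

(3) Choose $k$ with $k\Delta\geq D$, and $p$ such that $pB-D$ is very ample on the
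general fiber. Take $\chi_\delta$ and $b$ as in (2) with $N=0$. Apply Lemma
\ref{key}, with one factor and $\delta\ll\e$, to the weight
\[
\psi_{k\Delta-D}+k\lambda_\delta+p\bigl((1-\e)\chi_\delta+\e b\bigr)
\]
on $(pB-D)-kK_{\cR}$.
\end{proof}

\subsection{Proof of Theorem \ref{rc}}

Take a line bundle $A$ that is very ample and projectively normal on the general
fiber. Put
\[
r:=h^0(R,A),\qquad B:=rA-\det\cV(A),\qquad \cV_p:=\cV(pB)\quad(p\geq1).
\]

\begin{claim}\label{c1}
Every $\cV_p$ is a numerically flat vector bundle on $X$.
\end{claim}

\begin{proof}
By Proposition \ref{pos}\,(1) and (2), the bundle $B$ is weakly nef and $\cV_p$
is weakly positively curved. Put $\mu_p:=\det\cV_p/\operatorname{rank}\cV_p$.
By Proposition \ref{pos}\,(1) applied to $pB$, the $\QQ$-line bundle
\[
\frac1{pr}(pB-\mu_p)=A-N,\qquad N:=\frac1r\det\cV(A)+\frac1{pr}\mu_p,
\]
is weakly nef. By Proposition \ref{pos}\,(2), the class
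$\det\cV(A)-rN=-\mu_p/p$ is pseudo-effective. Now Proposition \ref{flat} applies.
\end{proof}

By Theorem \ref{simpson}, the $\cV_p$ carry flat connections for which
multiplication is horizontal. On a simply connected open set $\Omega\subset X$,
the horizontal sections form a graded ring $S=\bigoplus_{p\geq0}S_p$. By parallel
transport, $S\cong\bigoplus_pH^0(R,pB)$ for a fixed very general fiber $R$.
The evaluation maps $\ev\colon S_p\to H^0(\Omega,pB)$ define a meromorphic map
\[
\sigma\colon\Omega\dashrightarrow\operatorname{Proj}S\cong R .
\]
Any two of these local maps differ by an automorphism of $R$. So their fibers
define a foliation $\cH_g$ on $X$.

\begin{claim}\label{c2}
$T_X=\cR\oplus\cH_g$.
\end{claim}

\begin{proof}
By reflexivity, it suffices to show that $\sigma$ is holomorphic and
$d\sigma|_{\cR}$ is an isomorphism on $U$ and at one point of each boundary divisor.

The restriction of $\cV_p$ to a general fiber is trivial, and the fiber has no
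holomorphic $1$-forms. Hence the connection restricts to the trivial one, and
horizontal sections are constant along the fibers. On a fiber in $U$, the map
$\sigma$ is therefore the embedding given by $|B|$. This settles the assertion
on $U$.

Now let $\Omega$ be a flow box of a boundary divisor $P$. Choose $(0,t_0)\in P$
at which every $pB$ has an adapted frame. Let $0\neq s\in S_p$, and put
$u:=\ev(s)$. Near $(0,t_0)$ we can write $s=\sum c_ae_a$ in an adapted frame.
The $c_a$ depend only on $t$, and they do not all vanish at $t_0$ because $s$ is
horizontal. Hence
\[
u(\cdot,t_0)=\sum c_a(t_0)e_a(\cdot,t_0)\not\equiv0 .
\]
For general $t$, the function $u(\cdot,t)$ is the restriction of a non-zero section
of $pB$ on $R_t$. The divisor of that section has volume
$p\,c_1(B)\cdot\omega^{d-1}\cdot R$. Letting $t\to t_0$ in the Poincar\'e--Lelong
formula, we see that the divisor of $u(\cdot,t_0)$ in $\mathbb D^d$ has volume
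$O(p)$. By Lelong's inequality, $u(\cdot,t_0)$ vanishes to order at most $Cp$ at
each point of $\frac12\mathbb D^d$, with $C$ independent of $p$ and $s$.

Choose $z_0\in\frac12\mathbb D^d$ such that some element of $\ev(S_1)$ is non-zero
at $(z_0,t_0)$ and $\sigma(\cdot,t_0)$ has constant rank $d'$ near $z_0$. Its image
is a germ of a $d'$-dimensional submanifold of $R$. By the bound on vanishing
orders, $S_p$ injects into the space of jets of order at most $Cp$ on this germ.
Thus $h^0(R,pB)=O(p^{d'})$, which forces $d'=d$.
\end{proof}

So $\cR$ is a regular foliation with a compact rationally connected leaf.
By \cite[Corollary 2.11]{Hor07}, it is the relative tangent bundle of a smooth
fibration $X\to W_0$. This fibration is locally constant by Claim \ref{c2}.
The local maps $\sigma$ are the projections to the fiber. Also
$B=\sigma^*\cO(1)$, because $\ev(S_1)$ has no fixed divisor by the proof above.

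\begin{claim}\label{c3}
Every component $D$ of $\Delta$ dominates $W_0$ and is $\cH_g$-invariant.
\end{claim}

\begin{proof}
For $p\gg0$, the sheaf $\cV(pB-D)$ is weakly positively curved, by Proposition
\ref{pos}\,(2) and (3). Its degree is at most $0$, as it is a subsheaf of $\cV_p$.
So it is numerically flat by Proposition \ref{flat}, and it is a horizontal
subbundle of $\cV_p$ by Theorem \ref{simpson}.

If $D$ did not dominate $W_0$, we would have $\cV(pB-D)=\cV_p(-D)$ by Lemma
\ref{sheaf}\,(2), and this sheaf has negative degree. Hence $D$ dominates $W_0$.
Over a dense open subset of $W_0$, it is the common zero set of the horizontal
sections of $\cV(pB-D)$. So it is locally a union of fibers of $\sigma$.
\end{proof}

It remains to see that $L=-(K_{\cR}+\Delta)$ is nef. It is nef on $R$, since it is
weakly nef. For divisible $m$ and $p\gg0$, the line bundle $G:=p(mL+B)$ is weakly
nef and very ample on the fibers. Locally over $W_0$ it is the pull-back by
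$\sigma$ of a line bundle on $R$ that is linearized under the monodromy. Hence
$\cV(G)$ has a flat connection, and $c_1(\cV(G))=0$. By Propositions
\ref{pos}\,(2) and \ref{flat}, the bundle $\cV(G)$ is numerically flat. So its
quotient $G$ is nef. Letting $m\to\infty$ completes the proof of Theorem
\ref{rc}.\qed

\section{Proof of the Main Results}\label{sec4}

Let $\varphi$, $\cF$, $\Delta$, $L$ be as in Theorem \ref{main2}. By Lemma
\ref{nonnef}, the bundle $L$ has weights with curvature at least $-\e\omega$ that
are smooth on the general fiber of $\varphi$. In particular, $L|_F$ is nef for
almost every fiber $F$.

\subsection{On the relative MRC fibration}

By \cite{Cam04}, the map $\varphi$ factors as
\[
X\overset{g}{\dashrightarrow}W\overset{h}{\longrightarrow}Y,
\]
where $g$ is almost holomorphic and restricts to the MRC fibration of a very
general fiber of $\varphi$. After bimeromorphic changes, $W$ and $Y$ are compact
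K\"ahler manifolds and $h$ is a fibration. Let $\cR\subset\cF$ be the foliation
induced by $g$, let $R$ be its general leaf, and put $d:=\dim R$. Put
\[
Q:=K_{\cF}-K_{\cR}=-(K_{\cR}+\Delta+L).
\]
This line bundle is trivial on $R$, since $R$ has trivial normal bundle in $F$.

\begin{prop}\label{psef}
The line bundle $Q$ is pseudo-effective.
\end{prop}

\begin{proof}
For almost every $y\in Y$, the fiber $Z:=h^{-1}(y)$ is the base of the MRC
fibration of $F:=\varphi^{-1}(y)$. So $Z$ is not uniruled, by \cite{GHS03} and
Lemma \ref{proj}. By \cite{Ou25}, a compact K\"ahler manifold that is not
uniruled has pseudo-effective canonical bundle. The pull-back of $K_Z$ maps
non-trivially to the determinant of the conormal sheaf of the MRC fibration of
$F$, and so this determinant is pseudo-effective. Theorem \ref{rc} thus applies
to $F\dashrightarrow Z$, with the nef bundle $L|_F$. It shows that $Z$ is
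bimeromorphic to a compact K\"ahler manifold with $c_1=0$, whose canonical bundle
is torsion by the Beauville--Bogomolov decomposition. By semicontinuity,
$h_*(kK_{W/Y})\neq0$ for some $k\geq1$.

Apply Theorem \ref{bergman}\,(1) over the smooth locus of $h$, with $G$ trivial,
and pull back by $g$. We obtain a psh weight $\beta$ on $kQ$ over a Zariski open
subset of $X$. It suffices to bound $\beta$ from above near a general point of any
prime divisor.

Near such a point, choose coordinates $(z,w,t)$ in which $\cR$ is spanned by the
$\partial_{z_i}$, and $\cF$ by the $\partial_{z_i}$ and $\partial_{w_j}$. Then $dw$
is a frame of $Q$. For almost every $t$, the plaque $\Pi$ of $\cF$ lies in a fiber
$F$ as above. For $u\in H^0(Z,kK_Z)$, the pull-back of $u$ to $F$ is holomorphic,
and it equals $u_0(w)\,dw^k$ on $\Pi$. We have
\[
\int_\Pi|u_0|^{2/k}\,d\lambda\leq C\int_F|g^*u|^{2/k}\wedge\omega^d
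=C\Bigl(\int_R\omega^d\Bigr)\|u\|^{2/k},
\]
with $C$ independent of $t$. The mean value inequality gives the required bound.
\end{proof}

Theorem \ref{rc} now applies to $g$. It shows that $L$ is nef, which is Theorem
\ref{main2}\,(2). It also shows that $c_1(Q)=0$, and that after replacing $W$ by
$W_0$ the map $g\colon(X,\Delta)\to W$ is a locally constant fibration. The
foliation $\cF$ is the inverse image of a foliation $\cK$ on $W$, which is induced
by an almost holomorphic fibration $W\dashrightarrow Y$. As $g^*K_{\cK}=Q$, we
have $c_1(K_{\cK})=0$.

\subsection{The case of numerically trivial canonical bundle}

The complement in the next proposition is constructed as in
\cite[Section 5]{LPT18}.

\begin{prop}\label{cy}
Let $\cK$ be the foliation induced by an almost holomorphic fibration of a
compact K\"ahler manifold $(W,\omega_W)$, and assume that $c_1(K_{\cK})=0$. Then
$T_W=\cK\oplus\cH_W$ for a foliation $\cH_W$. On a finite \'etale cover of $W$,
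the pull-back of $\cK$ is the relative tangent bundle of a smooth fibration.
\end{prop}

\begin{proof}
Let $Z$ be a general leaf. We may assume that $q:=\dim Z\geq1$. The foliation
gives a morphism $v\colon\Omega^q_W\to K_{\cK}$. The class
$v([\omega_W^q])\in H^q(W,K_{\cK})$ restricts to the non-zero class
$[\omega_W^q|_Z]\in H^q(Z,K_Z)$. Since $K_{\cK}$ is Hermitian flat, the harmonic
representative of this class is the conjugate of a closed form
$\eta\in H^0(W,\Omega^q_W\otimes K_{\cK}^{-1})$, and $\eta|_Z\neq0$.

The function $v(\eta)$ is thus a non-zero constant. Hence $v$ vanishes nowhere,
$\cK$ is a subbundle, and $\eta$ restricts to a nowhere vanishing $q$-form on
$\cK$. It follows that
\[
\cH_W:=\{\xi\in T_W\mid(\iota_\xi\eta)|_{\cK}=0\}
\]
is a complement of $\cK$.

To check integrability, work over a small open set of the base over which the
fibration is smooth. Let $\xi_1,\xi_2$ be the lifts to $\cH_W$ of two coordinate
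vector fields. Their bracket is vertical, and $d\eta=0$ gives
\[
\iota_{[\xi_1,\xi_2]}\eta
=\mathcal L_{\xi_1}\iota_{\xi_2}\eta-\mathcal L_{\xi_2}\iota_{\xi_1}\eta
+d(\iota_{\xi_2}\iota_{\xi_1}\eta).
\]
The first two terms vanish on the fibers, because the flows of the $\xi_i$
preserve the fibration. The last term vanishes on the fibers, because holomorphic
forms with Hermitian flat coefficients on a compact K\"ahler manifold are closed.
Therefore $[\xi_1,\xi_2]=0$.

By global stability \cite{Per01}, all leaves of $\cK$ are compact with finite
holonomy. So the leaf space is a compact orbifold $Y_0$. By transport along
$\cH_W$, the map $W\to Y_0$ is locally of the form
$(\mathbb B\times Z)/\Gamma_y\to\mathbb B/\Gamma_y$. Here $\mathbb B$ is a ball,
and the finite holonomy group $\Gamma_y$ acts diagonally, and freely on $Z$.
Thus $W\to Y_0$ is a flat bundle whose monodromy
$\varrho\colon\pi_1^{\rm orb}(Y_0)\to\Aut(Z)$ is injective on every $\Gamma_y$.

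The image of $\varrho$ is finitely generated and fixes the class $[\omega_W|_Z]$.
The stabilizer of a K\"ahler class in $\Aut(Z)$ has finitely many components
\cite{Fuj78,Lie78}, and $\Aut^0(Z)$ is a torus since $c_1(Z)=0$. Hence the image
of $\varrho$ is virtually abelian, and it has a torsion-free normal subgroup of
finite index. The corresponding finite orbifold cover $Y'\to Y_0$ is a manifold.
The orbifold fiber product $W\times_{Y_0}Y'$ is the required cover of $W$.
\end{proof}

\subsection{Proofs of Theorems \ref{main2} and \ref{main1}}

\begin{proof}[Proof of Theorem \ref{main2}]
We have already proved (2). Put $\cH:=\cH_g\cap(dg)^{-1}(\cH_W)$. This subbundle
is integrable and complementary to $\cF$. By Claim \ref{c3}, every component of
$\Delta$ dominates $Y$ and is invariant under $\cH\subset\cH_g$. This proves (1).

Let $W'\to W$ be the cover in Proposition \ref{cy}, with its smooth fibration
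$W'\to Y'$, and put $X':=X\times_WW'$. Then $X'\to Y'$ is a smooth fibration.
The pull-back of $\cH$ is an integrable complement of its relative tangent bundle,
and is tangent to $\Delta'$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\cF$ be the foliation induced by $f$, and put $m:=\dim Y$. The natural map
\[
f^*K_Y\longrightarrow\det(T_X/\cF)^*\subset\Omega^m_X
\]
has an effective zero divisor $E$ that does not dominate $Y$, and
$K_{X/Y}=K_{\cF}+E$. Apply Theorem \ref{main2} to the divisor $\Delta+E$.
By (2), the bundle $-(K_{X/Y}+\Delta)$ is nef. By (1), we have $E=0$, and $\cF$ is
a subbundle. So $f^*K_Y$ is a subbundle of $\Omega_X^m$, which means that $f$ is
smooth. Finally, $\cH$ is an integrable complement of $T_{X/Y}$ that is tangent to
$\Delta$. Hence $f$ is a locally constant fibration of $(X,\Delta)$.
\end{proof}

\begin{thebibliography}{MWWZ}

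\bibitem[BS94]{BS94} S.~Bando, Y.-T.~Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in: Geometry and analysis on complex manifolds, World Scientific, 1994.

\bibitem[BFPT]{BFPT} F.~Bernasconi, S.~Filipazzi, Zs.~Patakfalvi, N.~Tsakanikas, \emph{A counterexample to the log canonical Beauville--Bogomolov decomposition}, arXiv:2407.17260.

\bibitem[BP08]{BP08} B.~Berndtsson, M.~P\u aun, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. 145 (2008).

\bibitem[Bou04]{Bou04} S.~Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).

\bibitem[Cam04]{Cam04} F.~Campana, \emph{Orbifolds, special varieties and classification theory: an appendix}, Ann. Inst. Fourier 54 (2004).

\bibitem[CCM21]{CCM21} F.~Campana, J.~Cao, S.~Matsumura, \emph{Projective klt pairs with nef anti-canonical divisor}, Algebr. Geom. 8 (2021).

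\bibitem[Cao17]{Cao17} J.~Cao, \emph{Ohsawa--Takegoshi extension theorem for compact K\"ahler manifolds and applications}, in: Complex and symplectic geometry, Springer, 2017.

\bibitem[Cao19]{Cao19} J.~Cao, \emph{Albanese maps of projective manifolds with nef anticanonical bundles}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[CGP23]{CGP23} J.~Cao, H.~Guenancia, M.~P\u aun, \emph{Variation of singular K\"ahler--Einstein metrics: Kodaira dimension zero}, J. Eur. Math. Soc. 25 (2023).

\bibitem[CH19]{CH19} J.~Cao, A.~H\"oring, \emph{A decomposition theorem for projective manifolds with nef anticanonical bundle}, J. Algebraic Geom. 28 (2019).

\bibitem[CH24]{CH24} B.~Claudon, A.~H\"oring, \emph{Projectivity criteria for K\"ahler morphisms}, preprint, 2024.

\bibitem[DPS94]{DPS94} J.-P.~Demailly, T.~Peternell, M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).

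\bibitem[DPS96]{DPS96} J.-P.~Demailly, T.~Peternell, M.~Schneider, \emph{Compact K\"ahler manifolds with Hermitian semipositive anticanonical bundle}, Compositio Math. 101 (1996).

\bibitem[Den21]{Den21} Y.~Deng, \emph{A note on the Simpson correspondence for semistable Higgs bundles}, Pure Appl. Math. Q. 17 (2021).

\bibitem[Dru17]{Dru17} S.~Druel, \emph{On foliations with nef anti-canonical bundle}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[EIM23]{EIM23} S.~Ejiri, M.~Iwai, S.~Matsumura, \emph{On asymptotic base loci of relative anti-canonical divisors of algebraic fiber spaces}, J. Algebraic Geom. 32 (2023).

\bibitem[FW26]{FW26} X.~Fu, J.~Wang, \emph{On a conjecture of Demailly--Peternell--Schneider: the K\"ahler case}, arXiv:2608.20679.

\bibitem[Fuj78]{Fuj78} A.~Fujiki, \emph{On automorphism groups of compact K\"ahler manifolds}, Invent. Math. 44 (1978).

\bibitem[GHS03]{GHS03} T.~Graber, J.~Harris, J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

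\bibitem[HPS18]{HPS18} C.~Hacon, M.~Popa, C.~Schnell, \emph{Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun}, Contemp. Math. 712 (2018).

\bibitem[H\"or07]{Hor07} A.~H\"oring, \emph{Uniruled varieties with split tangent bundle}, Math. Z. 256 (2007).

\bibitem[Lie78]{Lie78} D.~Lieberman, \emph{Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds}, Lecture Notes in Math. 670 (1978).

\bibitem[LPT18]{LPT18} F.~Loray, J.~V.~Pereira, F.~Touzet, \emph{Singular foliations with trivial canonical class}, Invent. Math. 213 (2018).

\bibitem[Mat22]{Mat22} S.~Matsumura, \emph{Open problems on structure of positively curved projective varieties}, arXiv:2211.09153.

\bibitem[MWWZ]{MWWZ} S.~Matsumura, J.~Wang, X.~Wu, Q.~Zhang, \emph{Beauville--Bogomolov--Yau decomposition for K\"ahler generalized pairs}, arXiv:2506.23218.

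\bibitem[MW23]{MW23} S.~Matsumura, X.~Wu, \emph{Compact K\"ahler three-folds with nef anti-canonical bundle}, arXiv:2304.03163.

\bibitem[NW23]{NW23} P.~Naumann, X.~Wu, \emph{Albanese map for K\"ahler manifolds with nef anticanonical bundle}, arXiv:2310.06695.

\bibitem[Ou21]{Ou21} W.~Ou, \emph{Foliations whose first Chern class is nef}, preprint, 2021.

\bibitem[Ou25]{Ou25} W.~Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

\bibitem[PT18]{PT18} M.~P\u aun, S.~Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, J. Algebraic Geom. 27 (2018).

\bibitem[Per01]{Per01} J.~V.~Pereira, \emph{Global stability for holomorphic foliations on K\"ahler manifolds}, Qual. Theory Dyn. Syst. 2 (2001).

\bibitem[PS98]{PS98} T.~Peternell, F.~Serrano, \emph{Threefolds with nef anticanonical bundles}, Collect. Math. 49 (1998).

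\bibitem[Sch61]{Sch61} G.~Scheja, \emph{Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen}, Math. Ann. 144 (1961).

\bibitem[Sim92]{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[Wan21]{Wan21} J.~Wang, \emph{On the Iitaka conjecture $C_{n,m}$ for K\"ahler fibre spaces}, Ann. Fac. Sci. Toulouse Math. 30 (2021).

\bibitem[Wu22]{Wu22} X.~Wu, \emph{Strongly pseudo-effective and numerically flat reflexive sheaves}, J. Geom. Anal. 32 (2022).

\end{thebibliography}

\end{document}
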